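# Macdonald polynomials as spherical integrals on loop groups over local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split simple group, $F$ a local field and $s$ a positive real number. Each Schubert cell of the affine Grassmannian $G(F((u)))/G(F[[u]])$ carries exactly one conformal probability measure of level $s$. If $F$ is non-archimedean, with residue field of $1/t$ elements, the spherical transform of this measure is the Macdonald polynomial with parameters $(q,t)=(t^s,t)$, and the Hecke operators of $G(F)$ become Macdonald's difference operators. If $F=\mathbb R$ or $\mathbb C$ and $G=GL_n$, the same measures give the Jack polynomials with parameter $s$, as expected mixed discriminants of random unitary loops. We also show that in types $D$ and $E$ no ordinary Gelfand pair can account for all values of the parameters.

## Introduction

The polynomials $P_\lambda(q,t)$ of [14] give zonal spherical functions on a $p$-adic group when $q=0$. They give zonal spherical functions on real symmetric spaces in certain limits as $(q,t)\to(1,1)$. In introducing them, Macdonald asked whether some group-like object with two parameters lies behind the whole family.

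This paper offers an answer. The object is the loop group $G(F((u)))$ of a split simple group over a local field $F$, together with a real level $s>0$. The field supplies $t$, and the level supplies $q=t^s$. The level enters as the exponent of a conformal measure, in the sense of Patterson and Sullivan [20], on the affine Grassmannian $X=G(F((u)))/G(F[[u]])$. We shall prove the following.

(i) For every local field, the extreme conformal probability measures $\mu_\lambda$ are indexed by the dominant weights.

(ii) Let $F$ be non-archimedean, with residue field $\mathbb F$ of $1/t$ elements. A point of $X$ reduces to a point of the affine Grassmannian over $\mathbb F$, where we can evaluate a zonal spherical function of $G(\mathbb F((u)))$. The integral of this value against $\mu_\lambda$ is $P_\lambda(t^s,t)$, suitably normalized. Thus $q$ may be any number in $(0,1)$.

(iii) Let $F=\mathbb R$ or $\mathbb C$ and $G=GL_n$. A point of $X$ is then represented by a unitary polynomial loop, and we can form the mixed discriminant of $n$ of its values. The integral of this against $\mu_\lambda$ is the normalized Jack polynomial with parameter $s$. So the archimedean places give Macdonald's limit $(q,t)\to(1,1)$, for every value of the Jack parameter.

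(iv) The Hecke operators of the subgroup $G(F)$ of constant loops act diagonally on the $\mu_\lambda$. In case (ii), the two operators that Macdonald constructed from minuscule and quasi-minuscule weights are among them.

Quantum groups realize the polynomials along certain curves $t=q^k$ (Noumi [17], Letzter [11], and Etingof and Kirillov [6] in type $A$). Two other lines of work are closer to ours. Kapranov [9] obtained the double affine Hecke algebra from loop groups over $p$-adic fields; see also [2]. Mellit [16] expressed the modified Macdonald polynomials of type $A$ as weighted counts of points on nilpotent affine Springer fibres. Statement (ii) is a counterpart of his formula for all root systems, with affine Schubert varieties in place of nilpotent orbits, and the idea of a weighted count over arcs is his.

The proof compares a rank one integral, of the kind computed by Casselman [3], with the recursion of Knop, Sahi and Cherednik [10, 5], which we quote. The archimedean calculation is of the kind used for petite $K$-types [1].

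The answer has limits. We treat Macdonald's pairs $(R,R^\vee)$ with $R$ reduced and a single parameter $t$, which in (ii) is the reciprocal of a prime power. Statement (iii) is proved only in type $A$. Our object is also not a Gelfand pair, and we do not prove the positivity of structure constants that a Gelfand pair would give. In general that positivity is false, as we show in §9.

Sections 1 and 2 fix the notation. The main result is Theorem (3.2), which is proved in §§4–7. Section 8 treats particular cases, and §10 states a conjecture.

## §1

Let $R$ be a reduced irreducible root system in a Euclidean space $V$, with Weyl group $W$, positive roots $R^+$, simple roots $\alpha_1,\dots,\alpha_n$, weight lattice $P$ and dominant weights $P^{++}$. Normalize the scalar product so that $|\alpha|^2=2$ for short roots. If there is only one root length, all roots count as short. Put
$$d_\alpha=\tfrac12|\alpha|^2,\qquad \alpha^\vee=\alpha/d_\alpha,\qquad \rho=\tfrac12\sum_{\alpha\in R^+}\alpha^\vee .$$

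Let $\varphi$ be the highest short root. Then
$$\sum_{\alpha\in R^+}\langle v,\alpha^\vee\rangle\,\alpha^\vee=hv\quad(v\in V),\qquad h=1+\langle\varphi,\rho\rangle. \tag{1.1}$$
Indeed the left side is a constant multiple of $v$, by irreducibility. The constant is found by taking $v=\varphi$, since $\langle\varphi,\alpha^\vee\rangle$ is $0$ or $1$ for positive $\alpha\ne\varphi$.

Let $P_\lambda(x;q,t)$ be the polynomial of [14] for the pair $(R,R^\vee)$, with $q_\alpha=q^{d_\alpha}$ and all $t_\alpha=t$. We regard it as a function of $x\in\operatorname{Hom}(P,\mathbb C^*)$. Write $q^\lambda t^\rho$ for the point at which $x^v=q^{\langle\lambda,v\rangle}t^{\langle\rho,v\rangle}$, and put
$$\tilde P_\lambda(x;q,t)=P_\lambda(x;q,t)/P_\lambda(t^\rho;q,t).$$

Let $\alpha_0=-\varphi$. For $0\le i\le n$ put $d_i=d_{\alpha_i}$ and
$$a_i(v)=\langle v,\alpha_i^\vee\rangle+\delta_{i0},\qquad w_iv=v-a_i(v)\alpha_i .$$
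The $w_i$ generate the affine Weyl group, and the inequalities $a_i\ge0$ define the fundamental alcove.

For $v\in P$ let
$$\rho_v=\tfrac12\sum_{\alpha\in R^+}\varepsilon_\alpha\alpha^\vee,$$
where $\varepsilon_\alpha=1$ if $\langle v,\alpha^\vee\rangle>0$ and $\varepsilon_\alpha=-1$ otherwise. Fix $s>0$ and define
$$b_i(v)=s\,d_i\,a_i(v)+\langle\alpha_i,\rho_v\rangle. \tag{1.2}$$
The roots $\varepsilon_\alpha\alpha$ form a positive system, which contains $\alpha_i$ whenever $a_i(v)>0$. In that case, therefore, $b_i(v)>0$.

A *path* to $v\in P$ is a sequence of weights $v_0,v_1,\dots,v_l=v$ such that $v_0$ lies in the fundamental alcove, $v_j=w_{i_j}v_{j-1}$ and $a_{i_j}(v_{j-1})>0$. Every weight has a path. We write $b_j$ for $b_{i_j}(v_{j-1})$.

Let $\mathcal H$ be the Hecke algebra of $P\rtimes W$. It is generated by the elements of length zero and by $T_0,\dots,T_n$, where $(T_i-t^{-1})(T_i+1)=0$. Consider the module induced from the character $T_i\mapsto t^{-1}$ of the finite Hecke algebra. Bernstein's presentation identifies it with the group algebra $A=\mathbb R[P]$, with generator $1$. This is Cherednik's polynomial representation, restricted to the subalgebra generated by the Demazure–Lusztig operators and the multiplications. Our $T_i$ is $t^{-1/2}$ times the inverse of the customary generator.

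The symmetrizing idempotent $\mathbf e$ of the finite Hecke algebra projects $A$ onto $A^W$. There is a unique linear form on $A$ that takes the value $1$ at $1$ and transforms by the trivial character $T_i\mapsto t^{-1}$ of $\mathcal H$. On $A^W$ it is evaluation at $t^\rho$.

We use the following known result ([5]; [15, §§5.7, 5.10]; see also [18, 19]).

**(1.3)** *Let $\lambda\in P^{++}$ and $q=t^s$. Choose a path to $\lambda$, and let $\pi$ be the element of length zero with $\pi(0)=v_0$. Then*
$$\tilde P_\lambda(q,t)=\mathbf e\,R_l\cdots R_1\,\pi\cdot1,\qquad R_j=\frac{(1-t^{b_j})\,tT_{i_j}+(1-t)\,t^{b_j}}{1-t^{b_j+1}} .$$

The cited results say that $R_l\cdots R_1\pi\cdot1$ is a multiple of a nonsymmetric Macdonald polynomial, and that its symmetrization is a multiple of $P_\lambda$. We have scaled each $R_j$ to take the value $1$ in the trivial character, and this fixes the normalization.

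Two limits will be needed. When $s\to\infty$ we have $q\to0$ and $R_j\to tT_{i_j}$. When $t\to1$ with $s$ fixed, $T_i$ becomes the operator $w_i:e^v\mapsto e^{w_iv}$, and
$$R_j\longrightarrow\frac{b_j\,w_{i_j}+1}{b_j+1}. \tag{1.4}$$
In this second limit $\tilde P_\lambda$ tends to a normalized Jacobi polynomial [14, §11]. In type $A$ this is the Jack polynomial $P^{(s)}_\lambda(x)/P^{(s)}_\lambda(1,\dots,1)$.

## §2

Let $G$ be the split adjoint group over $\mathbb Z$ whose maximal torus $T$ has cocharacter lattice $P$ and whose roots are the $\alpha^\vee$. Let $\mathfrak g$ be its Lie algebra.

Let $F$ be a local field, and let $|c|$ be the factor by which multiplication by $c\in F$ scales Haar measure. In the non-archimedean case let $\mathcal O$ be the ring of integers, $\varpi$ a prime element and $\mathbb F$ the residue field. Put $t=|\varpi|$ and $K=G(\mathcal O)$, and give $\mathcal O$ measure $1$. In the archimedean case let $K$ be the standard maximal compact subgroup of $G(F)$.

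We recall some standard facts about the affine Grassmannian (see [23]). Let
$$X=G(F((u)))/G(F[[u]]),$$
and for $v\in P$ let $L_v$ be the coset of $u^{-v}$. Then $X$ is the disjoint union of the cells $X_\lambda=G(F[[u]])L_\lambda$, where $\lambda\in P^{++}$. Each cell lies in the set of $F$-points of a projective scheme over $\mathbb Z$.

An affine root $a=\alpha^\vee+m$ has a root subgroup $x_a(c)=x_{\alpha^\vee}(cu^m)$, which fixes $L_v$ if and only if $a(v)\ge0$. We call $a$ positive if it is positive inside the fundamental alcove.

Let $U$ be the kernel of the map $G(F[[u]])\to G(F)$. Let $N\supset U$ be the inverse image of the upper unipotent subgroup. The orbit $Y_v=NL_v$ is an affine space, with one coordinate for each positive affine root $a$ such that $a(v)<0$. Lebesgue measure $dL$ in these coordinates is $N$-invariant. If $\lambda$ is dominant, then $Y_\lambda=UL_\lambda$, and the Iwasawa decomposition of $G(F)$ gives $X_\lambda=KY_\lambda$.

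Let $\phi_i:SL_2(F)\to G(F((u)))$ be the homomorphism attached to $a_i$. Its restriction to the diagonal torus is the cocharacter $\alpha_i$. Put
$$g_i(c)=\phi_i\begin{pmatrix}c&-1\\1&0\end{pmatrix}.$$

**(2.1)** *If $a_i(v)>0$, then $(c,L)\mapsto g_i(c)L$ is a measure-preserving bijection of $F\times Y_v$ onto $Y_{w_iv}$.*

This is the usual induction on the length in the Bruhat decomposition.

We shall also need the Iwasawa decomposition of $g_i(c)$:
$$g_i(c)=k_i(c)\,\alpha_i(r)\,x_{a_i}(c'),\qquad |r|=\|(c,1)\|. \tag{2.2}$$
In the non-archimedean case $\|(c,1)\|=\max(|c|,1)$, and
$$k_i(c)=g_i(c)\ \text{ if } |c|\le1,\qquad k_i(c)=\phi_i\begin{pmatrix}1&0\\c^{-1}&1\end{pmatrix}\ \text{ if } |c|>1 .$$
In the archimedean case $r=(1+c\bar c)^{1/2}$ and
$$k_i(c)=\phi_i\begin{pmatrix}c/r&-1/r\\1/r&\bar c/r\end{pmatrix}.$$

Next we introduce a norm on $\mathfrak g(F)[u,u^{-1}]$. In the non-archimedean case it is the maximum norm in a basis of the lattice $\mathfrak g(\mathcal O)[u,u^{-1}]$. In the archimedean case it is the $L^2$ norm on the circle $|u|=1$, formed from a $K$-invariant scalar product and raised to the power $[F:\mathbb R]$. In both cases $K$ and the elements $k_i(c)$ act by isometries, and subquotients and their exterior powers inherit norms.

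A point $L=gG(F[[u]])$ of $X$ determines a lattice $\mathfrak g_L=\operatorname{Ad}(g)\mathfrak g[[u]]$. Let $M=\mathfrak g[[u]]$. For $m$ large, the top exterior power of $\mathfrak g_L/u^mM$ is a line
$$\ell(L)\subset\textstyle\bigwedge\big(u^{-m}M/u^mM\big).$$
The group $G(F[[u]])$ acts on this exterior algebra. We define
$$j(g,L)=\|ge\|/\|e\|\qquad\big(g\in G(F[[u]]),\ 0\ne e\in\ell(L)\big).$$
This does not depend on $m$, because $g$ has determinant $1$ on each quotient $u^mM/u^{m+1}M$. Clearly
$$j(gg',L)=j(g,g'L)\,j(g',L),\qquad j(k,L)=1\quad(k\in K).$$

For $g\in N$ we may equally compute $j(g,L)$ after replacing $M$ by the Lie algebra $M_i$ of the parahoric subgroup generated by $T(F)$, $N$ and $\phi_i(SL_2(F))$. The change multiplies $ge$ by a determinant of the unipotent element $g$, which is $1$.

We shall need the action of $T$ on $\ell(L_v)$ and on $Y_v$. The lattice $\mathfrak g_{L_v}$ contains the root spaces of the affine roots with $a(v)\ge0$. Counting these and using (1.1), we obtain
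$$\big(\text{weight of }\ell(L_v)\big)-\big(\text{weight of }\ell(L_{v'})\big)=2h\,(v-v'), \tag{2.3}$$
for either choice of $M$.

Now let $\alpha\in R^+$ and $m=\langle v,\alpha^\vee\rangle$. Then $Y_v$ has $\max(-m,0)$ coordinates of weight $\alpha^\vee$, and $\max(m-1,0)$ coordinates of weight $-\alpha^\vee$. By (1.1), the sum of the weights of the coordinates on $Y_v$ is therefore
$$J(v)=-hv+\rho+\rho_v. \tag{2.4}$$

## §3

Put $\kappa=(s+h)/2h$. We let $G(F[[u]])$ act on measures on $X$ by the rule
$$\int f\;d(g\cdot\mu)=\int f(gL)\,j(g,L)^{-\kappa}\,d\mu(L). \tag{3.1}$$
For $g\in K$ this is the ordinary action.

A finite positive measure, carried by finitely many cells $X_\lambda$, will be called *conformal of level $s$* if it is fixed by both $K$ and $U$. Since $U$ is normal in $G(F[[u]])$, each $g\in G(F)$ defines a *Hecke operator* on conformal measures:
$$\mathcal A_g\,\mu=\int_K kg\cdot\mu\;dk .$$

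The functions $\Phi_x$ that we shall integrate are defined as follows.

*Non-archimedean case.* By projectivity, each $L\in X$ has a reduction $\bar L$ in the affine Grassmannian $\bar X$ over $\mathbb F$. If $\bar L$ lies in the cell $\bar X_\eta$, we put
$$\Phi_x(L)=\tilde P_\eta(x;0,t).$$
By [13] and [14, §10], this is the value at $\bar L$ of the zonal spherical function of $G(\mathbb F((u)))$ with parameter $x$.

*Archimedean case.* Here we take $G=GL_n$ and $P=\mathbb Z^n$. The cells $X_\lambda$ are the same as for $PGL_n$, so everything above applies.

A *unitary loop* is an element of $GL_n(F[u,u^{-1}])$ that is unitary on $|u|=1$. By (2.1), (2.2) and induction along a path, each $L\in X$ is of the form $\gamma L_0$ for a unitary loop $\gamma$. This loop is unique up to right multiplication by $K$. For if a unitary loop fixes $L_0$, then it and its inverse are polynomial in both $u$ and $u^{-1}$, hence constant. We put
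$$\Phi_x(L)=D\big(\gamma(x_1^{-1}),\dots,\gamma(x_n^{-1})\big)\big/\det\gamma(1).$$
Here $D$ is the mixed discriminant, the symmetric multilinear form on $n\times n$ matrices with $D(B,\dots,B)=\det B$.

Finally, for $\xi\in V$ let
$$\omega_\xi(g)=\int_K|a(gk)|^{-\xi-\rho}\,dk$$
be the zonal spherical function of $G(F)$ with parameter $\xi$. Here $a(g)$ is the torus component in the Iwasawa decomposition $g=kan$, and $|v(r)|^\xi=|r|^{\langle v,\xi\rangle}$ for $v\in P$. The function $\omega_\xi$ depends only on the $W$-orbit of $\xi$.

**Theorem (3.2).** *Let $F$ be a local field and $s>0$.*

(i) *For each $\lambda\in P^{++}$ there is exactly one conformal probability measure $\mu_\lambda$ of level $s$ carried by $X_\lambda$. Every conformal measure of level $s$ is a finite non-negative combination of the $\mu_\lambda$.*

(ii) *If $F$ is non-archimedean, then*
$$\int_X\Phi_x\,d\mu_\lambda=\frac{P_\lambda(x;q,t)}{P_\lambda(t^\rho;q,t)},\qquad q=t^s .$$

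(iii) *If $F=\mathbb R$ or $\mathbb C$ and $G=GL_n$, then*
$$\int_X\Phi_x\,d\mu_\lambda=\frac{P^{(s)}_\lambda(x_1,\dots,x_n)}{P^{(s)}_\lambda(1,\dots,1)} .$$

(iv) *For $g\in G(F)$ we have $\mathcal A_g\mu_\lambda=\omega_{s\lambda+\rho}(g)\,\mu_\lambda$. In case* (ii), *the transform $\mu\mapsto\int\Phi_x\,d\mu$ carries $\mathcal A_{\varpi^{-\pi}}$, for a minuscule weight $\pi$, to a multiple of the operator $E_\pi$ of* [14, §5]. *It carries $\mathcal A_{\varpi^{-\varphi}}-1$ to a multiple of the operator $F_\varphi$ of* [14, §6].

## §4

For $v\in P$ define a function $H$ on $Y_v$ by
$$H(gL_v)=j(g,L_v)\qquad(g\in N).$$
This is well defined, because the stabilizer of $L_v$ in $N$ acts trivially on the line $\ell(L_v)$. Let
$$\nu_v=H^{-\kappa}\,dL,$$
a measure on $Y_v$. Since $H(gL)=j(g,L)H(L)$ for $g\in N$, the measure $\nu_v$ is fixed by $N$ under the action (3.1). If $v$ lies in the fundamental alcove, $\nu_v$ is the unit mass at $L_v$.

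The following recursion holds over every local field.

**Proposition (4.1).** *If $a_i(v)>0$, then for every measurable $f\ge0$,*
$$\int f\,d\nu_{w_iv}=\int_F\left(\int f\big(k_i(c)L\big)\,d\nu_v(L)\right)\|(c,1)\|^{-1-b_i(v)}\,dc .$$

*Proof.* Form the lines $\ell(L)$ with $M=M_i$, so that $N$, $T(F)$ and $\phi_i(SL_2(F))$ all act on the exterior algebra. Let $e_v$ be a unit vector in $\ell(L_v)$. For $L=gL_v$ with $g\in N$, put $e(L)=ge_v$, so that $H(L)=\|e(L)\|$.

We may take $g$ to be a product of elements $x_a(\cdot)$ with $a$ positive and $a(v)<0$. None of these roots is $a_i$, so $g_i(0)\,g\,g_i(0)^{-1}\in N$. Also $g_i(c)=x_{a_i}(c)g_i(0)$, and $g_i(0)e_v$ is a unit vector in $\ell(L_{w_iv})$. It follows that
$$H\big(g_i(c)L\big)=\|g_i(c)\,e(L)\| .$$

Write $g_i(c)=k_i(c)\,p$ as in (2.2), where $p=\alpha_i(r)x_{a_i}(c')$. The element $p$ preserves $Y_v$, and
$$p\,e(L)=r^m\,e(pL),$$
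where $m$ is the weight of the cocharacter $\alpha_i$ on $\ell(L_v)$. The weight of $\alpha_i$ on $\ell(L_{w_iv})$ is $-m$, because $g_i(0)$ inverts $\alpha_i$. So (2.3) gives
$$m=h\,\langle\alpha_i,v-w_iv\rangle=2h\,d_i\,a_i(v).$$
Since $k_i(c)$ is an isometry, we obtain
$$H\big(g_i(c)L\big)^{-\kappa}=|r|^{-(s+h)d_ia_i(v)}\,H(pL)^{-\kappa}. \tag{4.2}$$

Next, $p$ multiplies the measure $dL$ by $|r|^{\langle\alpha_i,J(v)\rangle}$. If $i\ne0$, then $\langle\alpha_i,v\rangle=d_ia_i(v)$ and $\langle\alpha_i,\rho\rangle=1$. If $i=0$, then $d_0=1$, $\langle\alpha_0,v\rangle=a_0(v)-1$ and $\langle\alpha_0,\rho\rangle=1-h$. In either case (2.4) gives
$$\langle\alpha_i,J(v)\rangle=-h\,d_ia_i(v)+1+\langle\alpha_i,\rho_v\rangle. \tag{4.3}$$

Now apply (2.1), and for each $c$ take $pL$ as the new variable. By (4.2) and (4.3), the resulting power of $|r|^{-1}$ is
$$(s+h)\,d_ia_i(v)+\langle\alpha_i,J(v)\rangle=1+b_i(v),$$
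which proves (4.1). ∎

Since $b_i(v)>0$, the integral $\int_F\|(c,1)\|^{-1-b_i(v)}dc$ converges. Hence every $\nu_v$ is finite. Let $\hat\nu_v$ be the probability measure proportional to it, and define
$$\mu_\lambda=\int_K k\cdot\hat\nu_\lambda\;dk\qquad(\lambda\in P^{++}). \tag{4.4}$$
This is a probability measure on $X_\lambda$. It is fixed by $K$, and also by $U$, because $K$ normalizes $U$ and $U$ fixes $\nu_\lambda$.

The group $KU$ acts transitively on $X_\lambda$, through a locally compact quotient. Two non-zero measures on a homogeneous space that have the same Radon–Nikodym cocycle are proportional. So $\mu_\lambda$ is the only conformal probability measure on $X_\lambda$. The restriction of a conformal measure to a cell is again conformal, and this completes the proof of (3.2)(i).

## §5

In this section $F$ is non-archimedean. Let $C$ be the space of finitely supported real measures on $\bar X$ that are invariant under the Iwahori subgroup of $G(\mathbb F[[u]])$.

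By Iwahori and Matsumoto [8], $\mathcal H$ acts on $C$, with
$$T_i\,\mu=\sum_{c\in\mathbb F}g_i(c)_*\,\mu ,$$
and $C$ is the module $A$ of §1, with the unit mass at $\bar L_0$ corresponding to $1$. Under this identification:

- $\pi\cdot1$ is the unit mass at $\bar L_{\pi(0)}$;
- $\mathbf e$ is averaging over $G(\mathbb F)$;
- the linear form of §1 is the total mass.

Let $\bar\nu_v$ be the image of $\hat\nu_v$ under reduction. The Iwahori subgroup of $G(\mathcal O[[u]])$ preserves both $H$ and $dL$, and it maps onto the Iwahori subgroup over $\mathbb F$. So $\bar\nu_v\in C$.

We now reduce (4.1), writing $b=b_i(v)$. Reduction commutes with the action of $\phi_i(SL_2(\mathcal O))$. For $|c|\le1$ the element $k_i(c)$ reduces to $g_i(\bar c)$, and each residue class has measure $t$. So this part of the integral gives $tT_i\bar\nu_v$.

For $|c|>1$ the element $k_i(c)$ reduces to the identity, and
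$$\int_{|c|>1}|c|^{-1-b}\,dc=\frac{(1-t)\,t^b}{1-t^b}.$$

The total mass of the two parts is $(1-t^{b+1})/(1-t^b)$. Dividing by it, we obtain
$$\bar\nu_{w_iv}=\frac{(1-t^b)\,tT_i+(1-t)\,t^b}{1-t^{b+1}}\;\bar\nu_v. \tag{5.1}$$
This is the operator that occurs in (1.3). By (4.4), the reduction of $\mu_\lambda$ is therefore
$$\bar\mu_\lambda=\mathbf e\,R_l\cdots R_1\,\pi\cdot1=\tilde P_\lambda(q,t). \tag{5.2}$$

Now replace each $R_j$ by $tT_{i_j}$, along a path to $\eta\in P^{++}$. By (2.1) over $\mathbb F$, the result is the uniform probability measure on $\bar X_\eta$. By (1.3) at $q=0$, this measure corresponds to $\tilde P_\eta(0,t)$.

The measure $\bar\mu_\lambda$ is uniform on each cell. Hence (5.2) says that
$$\tilde P_\lambda(x;q,t)=\sum_\eta\bar\mu_\lambda(\bar X_\eta)\,\tilde P_\eta(x;0,t)=\int_X\Phi_x\,d\mu_\lambda ,$$
which is (3.2)(ii).

## §6

In this section $F=\mathbb R$ or $\mathbb C$ and $G=GL_n$. Fix $x\in(\mathbb C^*)^n$, and let the group of unitary loops act on $(\mathbb C^n)^{\otimes n}$ by
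$$\tau(\gamma)=\det\gamma(1)^{-1}\;\gamma(x_1^{-1})\otimes\cdots\otimes\gamma(x_n^{-1}).$$

Let $\epsilon$ be the alternating sum of the tensors $f_{w(1)}\otimes\cdots\otimes f_{w(n)}$, where $w\in S_n$ and $(f_j)$ is the standard basis. Let $Z$ be the span of these tensors. The vector $\epsilon$ is fixed by $\tau(K)$, so we may define
$$\Psi(\gamma L_0)=\tau(\gamma)\epsilon .$$
Then $\Psi(\gamma L)=\tau(\gamma)\Psi(L)$ for every unitary loop $\gamma$, and
$$\Phi_x(L)=\langle\Psi(L),\epsilon\rangle/n!\,.$$
In particular $\Phi_x$ is $K$-invariant.

Define a linear map $\iota:A\to Z$ by $\iota(e^v)=\Psi(L_v)$. Since $g_i(0)L_v=L_{w_iv}$, we have
$$\tau(g_i(0))\,\iota(e^v)=\iota(e^{w_iv}). \tag{6.1}$$
Also, directly from the definitions,
$$\langle\iota(e^v),\epsilon\rangle/n!=\frac1{n!}\sum_{w\in S_n}x^{wv}. \tag{6.2}$$

The loops $k_i(c)$ and $g_i(0)$ have determinant $1$ and move only two of the basis vectors, say $f$ and $f'$. On these,
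$$k_i(c)f=\frac{cf+g_i(0)f}{r},\qquad k_i(c)f'=\frac{\bar cf'+g_i(0)f'}{r},\qquad r^2=1+c\bar c .$$
Each of the tensors spanning $Z$ contains $f$ and $f'$ exactly once. Hence, on $Z$,
$$\tau(k_i(c))=\frac{c\bar c+\tau(g_i(0))}{1+c\bar c}+(\text{terms odd in }c). \tag{6.3}$$

Give $F$ the probability measure proportional to $\|(c,1)\|^{-1-b}dc$, which is even in $c$. Under it, $1/(1+c\bar c)$ has the beta distribution with parameters $(b/2,1/2)$ if $F=\mathbb R$, and $(b,1)$ if $F=\mathbb C$. In both cases its mean is $b/(b+1)$.

So by (6.1) and (6.3), the mean of $\tau(k_i(c))\,\iota(y)$, for $y\in A$, is
$$\iota\Big(\frac{b\,w_i+1}{b+1}\,y\Big).$$
Using (4.1) and induction along a path to $\lambda$, we obtain
$$\int\Psi\,d\hat\nu_\lambda=\iota\left(\frac{b_lw_{i_l}+1}{b_l+1}\cdots\frac{b_1w_{i_1}+1}{b_1+1}\;e^{v_0}\right).$$

Pair this with $\epsilon$. Since $\Phi_x$ is $K$-invariant, the left side gives $\int\Phi_x\,d\mu_\lambda$. By (6.2), the right side gives the symmetrization of the expression in brackets. By (1.3) and (1.4), that is the normalized Jack polynomial. This proves (3.2)(iii).

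*Remark.* The proof also shows how to sample from $\mu_\lambda$. The random loop is
$$\gamma=k\,k_{i_l}(c_l)\cdots k_{i_1}(c_1)\,u^{-v_0},$$
where $k$ is Haar distributed in $K$, each $c_j$ has density proportional to $\|(c,1)\|^{-1-b_j}$, and all are independent. The Jack parameter enters only through the numbers $b_j$.

## §7

Let $F$ be arbitrary again, and let $g\in G(F)$. The measure $\mathcal A_g\mu_\lambda$ is conformal and is carried by $X_\lambda$. By (3.2)(i) it is a multiple of $\mu_\lambda$. By (4.4) the multiplier is the mean, over $k\in K$, of the total mass of $gk\cdot\hat\nu_\lambda$.

The upper unipotent subgroup of $G(F)$ fixes $\nu_\lambda$, and $K$ preserves total mass. It therefore remains to find the action of an element $a\in T(F)$.

With $M=\mathfrak g[[u]]$, the line $\ell(L_0)$ has weight $0$. So $\ell(L_\lambda)$ has weight $2h\lambda$ by (2.3), and
$$j(a,L)H(L)=|a|^{2h\lambda}H(aL)\qquad(L\in Y_\lambda).$$
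Also $a$ multiplies $dL$ by $|a|^{J(\lambda)}$. Hence, by (2.4),
$$a\cdot\nu_\lambda=|a|^{-(s+h)\lambda-J(\lambda)}\,\nu_\lambda=|a|^{-(s\lambda+\rho_\lambda)-\rho}\,\nu_\lambda .$$

The multiplier is therefore $\omega_{s\lambda+\rho_\lambda}(g)$. The longest element of the stabilizer of $\lambda$ in $W$ carries $\rho_\lambda$ to $\rho$, so this equals $\omega_{s\lambda+\rho}(g)$.

If $F$ is non-archimedean, Macdonald's formula [13] for the spherical function of $G(F)$ now gives
$$\mathcal A_{\varpi^{-\eta}}\,\mu_\lambda=\tilde P_\eta(q^\lambda t^\rho;0,t)\;\mu_\lambda\qquad(\eta\in P^{++}). \tag{7.1}$$
Write $m_\eta$ for the orbit sum of $e^\eta$. For minuscule $\pi$ the polynomial $P_\pi(0,t)$ is $m_\pi$, while $P_\varphi(0,t)$ is $m_\varphi$ plus a constant. So the eigenvalues of $\mathcal A_{\varpi^{-\pi}}$ and of $\mathcal A_{\varpi^{-\varphi}}-1$ are constant multiples of
$$m_\pi(q^\lambda t^\rho)\qquad\text{and}\qquad m_\varphi(q^\lambda t^\rho)-m_\varphi(t^\rho).$$
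Up to constant factors these are the eigenvalues of $E_\pi$ and $F_\varphi$ on $P_\lambda$, by [14, (5.17), (6.15)]. This completes the proof of Theorem (3.2).

Thus two $p$-adic groups take part in the theory. The spherical functions of $G(\mathbb F((u)))$ supply the variables $x$. The Hecke algebra of $G(F)$ supplies the commuting difference operators.

## §8

We now consider some particular cases. In (i)–(iii), $F$ is non-archimedean.

(i) Let $s\to\infty$, so that $q\to0$. By (5.1), $\bar\mu_\lambda$ tends to the uniform measure on $\bar X_\lambda$. We recover the zonal spherical functions of the $p$-adic group $G(\mathbb F((u)))$.

(ii) For any $s$, write
$$P_\lambda(q,t)=\sum_\eta h_{\lambda\eta}(q,t)\,P_\eta(0,t).$$
We have $P_\eta(t^\rho;0,t)=t^{\langle\eta,\rho\rangle}|\bar X_\eta|$ by [13]. So (3.2)(ii) gives
$$h_{\lambda\eta}(q,t)=t^{\langle\lambda-\eta,\rho\rangle}\;\frac{\mu_\lambda\{L:\bar L=\bar L_\eta\}}{\mu_\lambda\{L:\bar L=\bar L_\lambda\}} . \tag{8.1}$$
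The transition coefficients from Macdonald to Hall–Littlewood polynomials are thus $p$-adic volumes.

(iii) Let $R$ be simply laced and $s=1$, so that $q=t$. Then $P_\lambda$ is the Weyl character, and $h_{\lambda\eta}$ is Lusztig's $t$-analogue of weight multiplicity. By [12], the quotient of measures in (8.1) is then the trace of Frobenius on the stalk at $\bar L_\eta$ of the intersection cohomology complex of the Schubert variety, normalized to be $1$ on the open cell. So, up to a constant factor, the reduction of the conformal measure of level one is the intersection cohomology function.

(iv) Let $G=GL_2$ and $\lambda=(2,0)$. There is a path of one step, starting from $(1,1)$, with $b_1=s+1$.

In the non-archimedean case the reduction falls on the singular point with probability $(1-t)qt/(1-qt^2)$. This gives
$$P_{(2)}=m_{(2)}+\frac{(1+q)(1-t)}{1-qt}\,m_{(1,1)}.$$
In the archimedean case the integral is
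$$\frac{\tfrac12(s+1)(x_1^2+x_2^2)+x_1x_2}{s+2},$$
which is the normalized Jack polynomial.

## §9

One might hope to dispense with the cocycle in (3.1) and to realize the $P_\lambda$ as the zonal spherical functions of a Gelfand pair. The weights $\lambda$ would then index either double cosets, as in the $p$-adic case, or spherical representations, as in the compact case. Either way, suitable multiples of the $P_\lambda$ would have non-negative structure constants. We shall show that in general they do not.

**Proposition (9.1).** *Let $R$ be of type $D_n$ $(n\ge4)$ or $E_n$, and let $\frac12<q<1$. If $t>0$ is sufficiently small, the coefficient of $P_\lambda$ in $P_\varphi P_\lambda$ takes both signs as $\lambda$ varies. Hence no rescaling of the $P_\lambda$ has non-negative structure constants.*

*Proof.* For any irreducible simply laced $R$, write $P_\varphi=m_\varphi+c_R$. The path from $0$ to $\varphi$ has one step, with $t^{b_1}=qt^{h-1}$. So (1.3) gives
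$$P_\varphi(q,t)=P_\varphi(0,t)+\frac{(1-t)\,qt^{h-1}}{1-qt^{h-1}}\,P_\varphi(t^\rho;0,t).$$
As $t\to0$, the polynomial $P_\varphi(0,t)$ tends to the adjoint character, and $t^{h-1}P_\varphi(t^\rho;0,t)\to1$. Therefore
$$c_R\longrightarrow\operatorname{rank}R+q\qquad(t\to0). \tag{9.2}$$

We use the Pieri formula that results from the operator $F_\varphi$ and Cherednik's duality [4] (see [22]). It shows that the coefficient of $P_\lambda$ in $m_\varphi P_\lambda$ is
$$B_R(\lambda)=m_\varphi(t^\rho)-\sum_{\beta\in R}A_\beta(y),\qquad y=q^\lambda t^\rho,$$
where
$$A_\beta(y)=\frac{1-qty^\beta}{t^{1/2}(1-qy^\beta)}\prod_{\substack{\alpha\in R\\ \langle\alpha,\beta\rangle>0}}\frac{1-ty^\alpha}{t^{1/2}(1-y^\alpha)} .$$
Since $P_\varphi$ is orthogonal to $1$, we have $B_R(0)=-c_R$.

Let $I$ be a proper subset of the simple roots. Let $R_I$ be the subsystem it spans, with Weyl group $W_I$ and half-sum of positive roots $\rho_I$. Keep $\lambda$ orthogonal to $I$, and let its other coordinates tend to infinity. Each factor of $A_\beta$ belonging to a root outside $R_I$ then tends to $t^{-1/2}$ or $t^{1/2}$, according as that root is positive or negative. So
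$$A_\beta(y)\longrightarrow t^{-\langle\beta,\rho-\rho_I\rangle}A^I_\beta,$$
where $A^I_\beta$ is the product of the factors that belong to roots of $R_I$.

A root $\beta\notin R_I$ pairs with each root of $R_I$ to give $0$ or $\pm1$. Applying Macdonald's minuscule operator for $R_I$ to the constant $1$ shows that
$$\sum_{\beta'\in W_I\beta}A^I_{\beta'}=\sum_{\beta'\in W_I\beta}t^{-\langle\beta',\rho_I\rangle}.$$
In the limit, the terms with $\beta\notin R_I$ therefore cancel the corresponding terms of $m_\varphi(t^\rho)=\sum_\beta t^{-\langle\beta,\rho\rangle}$. The remaining terms sum to $\sum_{R'}B_{R'}(0)$, where $R'$ runs through the irreducible components of $R_I$.

Hence the coefficient of $P_\lambda$ in $P_\varphi P_\lambda$ tends to
$$c_R-\sum_{R'}c_{R'} .$$

If $I$ is empty, this is $c_R$, which is positive for small $t$ by (9.2). If $I$ omits only the branch node, there are three components, of total rank $n-1$. By (9.2) the expression then tends, as $t\to0$, to
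$$(n+q)-(n-1+3q)=1-2q<0 .$$

So both signs occur. Finally, rescaling the polynomials multiplies all these coefficients by the same non-zero factor. ∎

## §10

The negative coefficients in (9.1) occur at small level. In the simply laced case, there are none when $s=1$, where the $P_\lambda$ are characters, or when $s=\infty$, where they are $p$-adic spherical functions. We propose the following.

**Conjecture (10.1).** *If $R$ is simply laced and $0\le q\le t<1$, then the structure constants of the $P_\lambda(q,t)$ are non-negative.*

When $t$ is the reciprocal of a prime power and $q>0$, Theorem (3.2) turns this into a statement about measures. It says that for $s\ge1$ the product of the spherical transforms of two conformal measures is again the spherical transform of a conformal measure.

In type $A$, the duality that interchanges $q$ and $t$ would extend (10.1) to all $0<q,t<1$. It would then imply that the structure constants of Jack polynomials are non-negative, as Stanley's conjecture [21] predicts. It is also a discrete counterpart of the conjectured positive product formula for Bessel functions attached to root systems [7, Remark 3.23]. We have not been able to prove it.
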